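\documentclass[reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{deff}{Definition}
\newtheorem{remk}{Remark}

\begin{document}

\title[Ideals and confined subgroups]{On ideals and confined subgroups of simple locally finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an infinite simple locally finite group and let $K$ be a field of characteristic zero. A subgroup $H$ of $G$ is confined if some finite subgroup of $G$ has no regular orbit on the cosets of $H$. In the 1990s, Zalesskii conjectured that the augmentation ideal is the only nonzero proper ideal of $KG$ if and only if $G$ has no proper confined subgroup. We prove this conjecture and determine the groups with these properties. This solves Kaplansky's problem on augmentation ideals for locally finite groups in characteristic zero. Our method comes from the study of bases and subgroup depth. The main step is a uniform bound on fixed point ratios and character ratios in an arbitrary finite group with a simple quotient of Lie type. For non-finitary groups, we show that the equivalence holds in every characteristic, with at most one exception for each group.
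\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a nontrivial group and let $K$ be a field. The group algebra $KG$ has three obvious two-sided ideals, namely $0$, $KG$ and the augmentation ideal $\mathfrak{a}$. We say that $KG$ is \emph{augmentation simple} if it has no others, which forces $G$ to be simple. The problem of finding the groups with this property goes back to Kaplansky \cite{Kap}. Infinite examples, including P.~Hall's universal locally finite group, were given by Bonvallet, Hartley, Passman and Smith \cite{BHPS}. In the 1990s, Zalesskii began a systematic study of the problem for locally finite groups (see \cite{Z95}), in which the following notion is central.

\begin{deff}
A subgroup $H$ of a locally finite group $G$ is \emph{confined} if there is a finite subgroup $F$ of $G$ such that $H^g\cap F\ne 1$ for all $g\in G$. Equivalently, $F$ has no regular orbit on the cosets of $H$.
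\end{deff}

The following conjecture is recorded by Hartley and Zalesskii in \cite{HZ97}.

\begin{conj}[Zalesskii]
Let $G$ be an infinite simple locally finite group and let $K$ be a field of characteristic zero. Then $KG$ is augmentation simple if and only if $G$ has no proper confined subgroup.
\end{conj}

To describe the earlier work, we need some terminology. A \emph{Kegel factor} for a finite subgroup $F$ of $G$ is a pair $(X,M)$, where $X$ is a finite subgroup containing $F$, $M$ is normal in $X$, the quotient $X/M$ is a nonabelian simple group and $F\cap M=1$. We call the factor alternating, or of Lie type, if $X/M$ is. A \emph{Kegel cover} is a set of such pairs containing a Kegel factor for every finite subgroup. Every infinite simple locally finite group has a Kegel cover (see \cite[Chapter 4]{KW}), but one cannot always take $M=1$.

A group is \emph{finitary} over a field if it has a faithful module $W$ over that field with $\dim[W,g]<\infty$ for every element $g$. The finitary simple locally finite groups were classified by J.I.~Hall \cite{Hall}. By work of Meierfrankenfeld and Delcroix \cite{Mei,DeM}, the non-finitary ones fall into three classes. A group has \emph{$1$-type} if every Kegel cover contains an alternating factor, and it has \emph{$p$-type} if every Kegel cover contains a classical factor in characteristic $p$. The remaining groups have \emph{$\infty$-type}, and they have Kegel covers by classical groups in any given characteristic.

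Zalesskii \cite{Z91} treated the direct limits of finite alternating groups. Hartley and Zalesskii dealt with the periodic linear groups \cite{HZ93} and with the stable linear groups over finite fields \cite{HZ94}. Later, Leinen and Puglisi determined the confined subgroups of the finitary groups \cite{LP1} and studied the ideals for groups of $1$-type \cite{LP2}. As far as we know, the conjecture has remained open for general groups of $p$-type and $\infty$-type. Our main result establishes it in full.

\begin{theorem}\label{t:main}
Let $G$ be an infinite simple locally finite group and let $K$ be a field of characteristic zero. Then the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $KG$ is augmentation simple.
\item[{\rm (ii)}] $G$ has no proper confined subgroup.
\item[{\rm (iii)}] $G$ is not finitary over a finite field, and it has a Kegel cover with no alternating factors.
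\end{itemize}
\end{theorem}

\begin{remk}\label{r:main}
We add two comments on this result.
\begin{itemize}
\item[(a)] For a non-finitary group, (iii) says that $G$ has $p$-type or $\infty$-type.
\item[(b)] The main new assertion is that (iii) implies (i) and (ii). The groups that fail (iii) belong to the families studied in the papers above. We give a short direct treatment of them, which shows that (i) implies (ii) and (iii) over every field.
\end{itemize}
\end{remk}

Our approach is modelled on recent work of Burness \cite{Bur} on subgroup depth. The depth of a subgroup of a finite group is determined by the zero entries in the powers of its \emph{inclusion matrix}, which records the multiplicities in restrictions of irreducible characters. Burness rules out such zeros by finding regular orbits, and he finds regular orbits by estimating fixed point ratios. This builds on the connection between depth and bases in \cite{BKK} and on the probabilistic method of Liebeck and Shalev \cite{LS99}.

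Zalesskii's conjecture compares the same two phenomena. An ideal of $KG$ corresponds to zeros in the inclusion matrices of $F\leqslant X$ that persist as the finite subgroup $X$ grows, and a confined subgroup is a persistent lack of regular orbits. When $X$ is simple, both can be studied through character ratios, as in \cite{HZ93}. The difficulty is that we have no control over the subgroup $M$ in a Kegel factor. Our next result removes this difficulty.

For an element $t$ of a nonabelian finite simple group $T$, set
\[
\sigma_T(t)=\frac{\log|t^T|}{\sqrt{\log|T|}}.
\]
We write $\fpr(x,\Omega)$ for the proportion of points in a finite set $\Omega$ that are fixed by $x$.

\begin{theorem}\label{t:fin}
There are absolute constants $C,c>0$ with the following property. Let $X$ be a finite group with a normal subgroup $M$ such that $T=X/M$ is a simple group of Lie type, and let $Y$ be the smallest normal subgroup of $X$ with $X=YM$. Let $x\in X$ and set $\sigma=\sigma_T(xM)$.
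\begin{itemize}
\item[{\rm (i)}] If $X$ acts transitively on $\Omega$ and $Y$ acts nontrivially, then $\fpr(x,\Omega)\leqslant C2^{-c\sigma}$.
\item[{\rm (ii)}] If $\chi\in\Irr(X)$ and $Y\not\leqslant\ker\chi$, then $|\chi(x)|\leqslant C2^{-c\sigma}\chi(1)$.
\end{itemize}
\end{theorem}

\begin{remk}\label{r:fin}
For quasisimple $X$, part (ii) follows from a theorem of Larsen and Tiep \cite{LT}, which we use. The point of Theorem \ref{t:fin} is that $M$ is arbitrary. The result fails for $T=A_n$, as one sees from an element moving half of the points. This is why alternating factors appear in Theorem \ref{t:main}(iii).
\end{remk}

In positive characteristic, character ratios do not detect free submodules. However, regular orbits still do, and this leads to our final result.

\begin{theorem}\label{t:mod}
Let $G$ be a non-finitary simple locally finite group and let $K$ be a field of characteristic $\ell>0$. If $G$ has a Kegel cover by factors of Lie type in characteristics other than $\ell$, then $KG$ is augmentation simple.
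\end{theorem}

\begin{remk}\label{r:mod}
The hypothesis holds if $G$ has $\infty$-type, or $p$-type with $p\ne\ell$. Some restriction on $\ell$ is needed. For example, the union $G$ of the groups ${\rm SL}_{2^n}(2)$ under the embeddings $g\mapsto{\rm diag}(g,g)$ has $2$-type, and the natural map from $\F_2G$ to the union of the matrix algebras has a nonzero kernel that does not contain $\mathfrak a$. In positive characteristic, our results leave open the groups of $\ell$-type and the finitary groups that satisfy Theorem \ref{t:main}(iii).
\end{remk}

\section{Preliminaries}\label{s:prel}

Groups act on the right, logarithms have base $2$, and $c_1,c_2,\ldots$ denote positive absolute constants. We use the classification of finite simple groups throughout.

\subsection{Finite simple groups}

Suppose $T$ is classical, with a natural module of dimension $n$ over $\F_q$ (over $\F_{q^2}$ in the unitary case). For $t\in T$, let $\nu(t)$ be the codimension of the largest eigenspace of a preimage of $t$, computed over the algebraic closure. We need the following published results.

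\begin{thm}\label{t:facts}
Let $T$ be a nonabelian finite simple group and let $1\ne t\in T$.
\begin{itemize}
\item[{\rm (i)}] $T$ is generated by at most $c_1\log|T|/\log|t^T|$ conjugates of $t$.
\item[{\rm (ii)}] $T$ has an irreducible character of degree at least $|T|^{1/3}$.
\item[{\rm (iii)}] If $T$ is classical of dimension $n$ and $t$ has prime order, then $\log|t^T|\geqslant c_2\,n\,\nu(t)\log q$.
\end{itemize}
Now assume $T$ is of Lie type over $\F_q$, of untwisted rank $\rho$. Let $S$ be a quasisimple group with $S/Z(S)=T$ and let $1\ne\chi\in\Irr(S)$.
\begin{itemize}
\item[{\rm (iv)}] We have $\chi(1)\geqslant q^{c_3\rho}$.
\item[{\rm (v)}] Apart from finitely many groups $S$, we have $|\chi(y)|\leqslant\chi(1)^{1-c_4\log|y^S|/\log|S|}$ for all $y\in S$.
\end{itemize}
\end{thm}

Part (i) follows from the $2$-generation of $T$ and \cite[Theorem 1.1]{LS01}, which states that $(t^T)^m=T$ once $m$ exceeds an absolute multiple of $\log|T|/\log|t^T|$. Part (ii) is \cite[Theorem 12]{CHMN}, and (iii) follows from \cite[Lemma 3.4]{LS99}. Part (iv) follows from \cite{LaS}, and (v) is \cite[Theorem A]{LT}.

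Since $|T|\leqslant q^{4\rho^2}$, part (iv) gives
\begin{equation}\label{e:deg}
\log\chi(1)\geqslant \tfrac12c_3\sqrt{\log|T|\cdot\log q}.
\end{equation}
The same bound holds with $\chi(1)$ replaced by the degree of any nontrivial transitive action of $T$, and in particular by $|t^T|$. Therefore
\begin{equation}\label{e:sig}
\sigma_T(t)\geqslant \tfrac12c_3\sqrt{\log q},\qquad\text{and}\qquad \sigma_T(t)\geqslant c_2\,\nu(t)\ \text{ in the setting of (iii)},
\end{equation}
where the second bound uses $|T|\leqslant q^{n^2}$. Finally, if $y\in S$ has image $\bar y$ in $T$, then $|y^S|\geqslant|\bar y^T|$ and $|S|\leqslant|T|^2$. So (v) and \eqref{e:deg} give
\begin{equation}\label{e:qs}
|\chi(y)|\leqslant c_5\,2^{-c_6\sigma_T(\bar y)}\chi(1),
\end{equation}
where $c_5$ absorbs the finitely many exceptions.

The next observation is the form in which we use the probabilistic method.

\begin{prop}\label{p:reg}
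Let $F$ be a subgroup of a finite group $X$.
\begin{itemize}
\item[{\rm (i)}] If $\fpr(f,\Omega)\leqslant 1/|F|$ for all $1\ne f\in F$, then $F$ has a regular orbit on $\Omega$.
\item[{\rm (ii)}] If $\chi\in\Irr(X)$ and $|\chi(f)|\leqslant\chi(1)/|F|$ for all $1\ne f\in F$, then $\langle\chi_F,\psi\rangle>0$ for all $\psi\in\Irr(F)$.
\end{itemize}
\end{prop}

\begin{proof}
In (i), a random point has a nontrivial stabilizer with probability at most $(|F|-1)/|F|$. In (ii), we have $|F|\langle\chi_F,\psi\rangle\geqslant\chi(1)\psi(1)\big(1-(|F|-1)/|F|\big)>0$.
\end{proof}

\subsection{Groups with a simple quotient}\label{ss:quot}

In this subsection, $X$ is a finite group with a normal subgroup $M$ such that $T=X/M$ is nonabelian and simple.

\begin{prop}\label{p:Y}
There is a smallest normal subgroup $Y$ of $X$ with $X=YM$. It is perfect, and $R=Y\cap M$ is its unique maximal normal subgroup. Every normal subgroup of $X$ that does not contain $Y$ lies in $M$.
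\end{prop}

\begin{proof}
If two normal subgroups map onto $T$, then so does their commutator, and hence so does their intersection. This shows that $Y$ exists and is perfect, and it gives the last assertion. Suppose $S$ is normal in $Y$ and $S\not\leqslant R$. The $X$-conjugates of $S$ are normal subgroups of $Y$ that map onto $T$. Their intersection therefore maps onto $T$, and it is normal in $X$. Hence $S=Y$.
\end{proof}

We keep the notation $Y$ and $R$ from now on. By Proposition \ref{p:Y}, passing from $X$ to a subgroup containing $Y$ changes neither $T$ nor $Y$. Factoring out a normal subgroup that does not contain $Y$ preserves $T$ and replaces $Y$ by its image.

The next result transfers information from $T$ to arbitrary actions of $X$.

\begin{prop}\label{p:trans}
Let $x\in X\setminus M$, set $\sigma=\sigma_T(xM)$, and let $\alpha$ be the minimal number of conjugates of $xM$ that generate $T$.
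\begin{itemize}
\item[{\rm (i)}] Let $r$ be a prime and let $W$ be a finite $\F_rX$-module on which $Y$ acts nontrivially. Then $T$ is a section of ${\rm GL}_m(r)$ for some $m\leqslant\alpha\dim[W,x]$, and $\log|[W,x]|\geqslant\sigma/c_1$.
\item[{\rm (ii)}] If $X$ acts on a finite set and $Y$ acts nontrivially, then $x$ moves at least $\sigma/c_1$ points.
\end{itemize}
\end{prop}

\begin{proof}
In (i), we may assume that $W$ is faithful. Let $E$ be a subgroup that is generated by $\alpha$ conjugates of $x$ and maps onto $T$. Then $U=[W,E]$ has dimension $m\leqslant\alpha\dim[W,x]$. The normal subgroup $C_E(U)$ of $E$ acts trivially on $U$ and on $W/U$, so it is abelian and therefore lies in $M$. Thus $T$ is a quotient of $E/C_E(U)\leqslant{\rm GL}_m(r)$. It follows that
\[
\log|T|\leqslant (m\log r)^2\leqslant(\alpha\log|[W,x]|)^2,
\]
and Theorem \ref{t:facts}(i) gives the bound. For (ii), apply (i) to the permutation module over $\F_2$.
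\end{proof}

\begin{prop}\label{p:comp}
Let $A\leqslant Y$ be a normal subgroup of $X$ that is a central product of quasisimple groups $S_1,\ldots,S_k$. Then either $Y$ permutes the $S_i$ nontrivially, or $Y=S_1$.
\end{prop}

\begin{proof}
Suppose $Y$ normalizes $S_1$. Since $Y$ is perfect and ${\rm Out}(S_1)$ is solvable, we have $Y=S_1C_Y(S_1)$. Both factors are normal in $Y$, and the second is proper, so it lies in $R$. Hence $S_1\not\leqslant R$ and $S_1=Y$.
\end{proof}

\begin{prop}\label{p:prim}
Suppose $X$ has a faithful, irreducible and primitive module over an algebraically closed field. Let $A\leqslant Y$ be minimal among the non-central normal subgroups of $X$. Then $Z(A)$ consists of scalars and one of the following holds:
\begin{itemize}
\item[{\rm (a)}] $W=A/Z(A)$ is an elementary abelian $r$-group on which $Y$ acts nontrivially, and commutation induces a nondegenerate $X$-invariant alternating form on $W$.
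\item[{\rm (b)}] $A$ is a central product of quasisimple groups $S_1,\ldots,S_k$, which $Y$ permutes nontrivially.
\item[{\rm (c)}] $Y$ is quasisimple.
\end{itemize}
\end{prop}

\begin{proof}
By Clifford's theorem, every normal subgroup of $X$ acts homogeneously, so abelian normal subgroups consist of scalars. Thus $A$ is nonabelian, $Z(A)=A\cap Z(X)$, and $W=A/Z(A)$ is a chief factor of $X$.

Suppose $W$ is abelian. If $Y$ acts trivially on $W$, then $[A,Y,Y]=1$. Since $Y$ is perfect, the three subgroups lemma gives $[A,Y]=1$, which is impossible because $A\leqslant Y$ is nonabelian. So (a) holds. If $W$ is nonabelian, then $A$ is perfect by minimality. It is therefore a central product of quasisimple groups, and we apply Proposition \ref{p:comp}.
\end{proof}

\subsection{Kegel covers}\label{ss:kegel}

Let $G$ be an infinite simple locally finite group with a Kegel cover $\cK$. For each finite subgroup $E$, consider the set of Kegel factors for $E$ in $\cK$. These sets have the finite intersection property, so they all belong to some ultrafilter $\cU$ on $\cK$. Limits over $\cK$, and the phrase \emph{almost all}, will refer to $\cU$. Note that $|X/M|\to\infty$. If each $X$ acts on a set, then $G$ acts on the ultraproduct of these sets. We use the same symbol for an element of $X$ and its image in $T=X/M$.

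The following ultraproduct argument is standard in this area (see \cite{Hall,Mei}).

\begin{prop}\label{p:large}
Suppose every factor in $\cK$ is of Lie type, and let $1\ne f\in G$.
\begin{itemize}
\item[{\rm (i)}] If $G$ is not finitary over a finite field, then $\sigma_T(f)\to\infty$.
\item[{\rm (ii)}] If $G$ is not finitary over any field, then almost all $T$ are classical and $\nu(f)\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
First suppose that almost all $T$ are classical, with $n\to\infty$ and $\nu(f)$ bounded. Let $V$ be the ultraproduct of the natural modules. It is an infinite-dimensional space over the ultraproduct $k$ of the underlying fields, and $G$ embeds in ${\rm PGL}(V)$. When $n>2\nu(f)$, the eigenvalue with the largest eigenspace is Galois invariant, so it lies in the underlying field. Hence $f$ has a preimage $\hat f\in{\rm GL}(V)$ with $\dim[V,\hat f]<\infty$. The conjugates of $\hat f$ under the preimage of $G$ generate a finitary group, which contains no nontrivial scalars and maps onto $G$. So $G$ is finitary over $k$.

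For (i), we may assume $f$ has prime order, since taking powers cannot increase class sizes. If $\sigma_T(f)$ is bounded on a set in $\cU$, then so is $q$, by \eqref{e:sig}. Thus the rank tends to infinity and almost all $T$ are classical, and \eqref{e:sig} shows that $\nu(f)$ is bounded. We are now in the situation above with $k$ finite, which is a contradiction.

In (ii), the rank tends to infinity, since otherwise an ultraproduct of faithful modules of bounded dimension would show that $G$ is linear. The result follows from the first paragraph.
\end{proof}

\section{Proof of Theorem \ref{t:fin}}\label{s:fin}

We may assume $x\notin M$. Call a quantity \emph{small} if it is at most $C2^{-c\sigma}$ for some absolute constants $C,c>0$. There are only finitely many cases below, so it suffices to show that the relevant ratio is small in each of them.

\subsection{Fixed point ratios}

Here we prove (i). The normal subgroup $Y$ has no fixed points on $\Omega$. By treating each orbit of $Y\langle x\rangle$ separately, we may assume $X=Y\langle x\rangle$. If $Y$ is intransitive, then $x$ permutes its orbits in a single cycle and has no fixed points. So we may assume $Y$ is transitive. Passing to a system of maximal blocks cannot decrease the fixed point ratio. After factoring out the kernel, we may therefore assume $X$ is a primitive permutation group.

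Let $A\leqslant Y$ be a minimal normal subgroup of $X$, so $A$ is transitive. We may assume $x$ fixes a point $\omega$. Set $B=A_\omega$. For $a\in A$, the point $\omega^a$ is fixed by $x$ if and only if $a^xa^{-1}\in B$. Hence
\begin{equation}\label{e:prob}
\fpr(x,\Omega)=\Pr\nolimits_{a\in A}\big(a^xa^{-1}\in B\big).
\end{equation}
By Proposition \ref{p:comp}, there are three cases to consider.

\medskip
\noindent\emph{Case 1. $A$ is abelian.}
\medskip

Here $B=1$ and $C_X(A)=A$, so $Y$ acts nontrivially on $A$. The probability in \eqref{e:prob} is $1/|[A,x]|$, which is small by Proposition \ref{p:trans}(i).

\medskip
\noindent\emph{Case 2. $A=Y$ is simple.}
\medskip

In this case $X=Y\times M$, and $M\cong X/Y$ is cyclic. A nontrivial abelian normal subgroup of a primitive group is self-centralizing, so $M=1$ and $X=T$. Decomposing the permutation character gives
\[
\fpr(x,\Omega)\leqslant\frac1{|\Omega|}+\max_{1\ne\chi\in\Irr(T)}\frac{|\chi(x)|}{\chi(1)}.
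\]
This is small by \eqref{e:deg} and \eqref{e:qs}, since $\sigma\leqslant\sqrt{\log|T|}$.

\medskip
\noindent\emph{Case 3. $A=S_1\times\cdots\times S_k$, and $Y$ permutes the simple factors nontrivially.}
\medskip

Write $S_i^x=S_{i\pi}$ and let $J$ be the set of indices moved by $\pi$. Then $|J|\geqslant\sigma/c_1$ by Proposition \ref{p:trans}(ii). The coordinates $a_i$ of a random element $a\in A$ are independent, and $d=a^xa^{-1}$ has coordinates
\[
d_j=(a_{j\pi^{-1}})^x\,a_j^{-1}.
\]
For each $j\in J$, we will define an event $\mathcal E_j$ that is implied by $d\in B$ and has probability at most $3/4$.

Since $X=AX_\omega$, the group $X_\omega$ permutes the $S_i$ transitively, and it normalizes $B$. So $B$ contains no $S_i$, and the projections $B_j$ of $B$ to the factors $S_j$ are either all proper or all surjective. If they are proper, let $\mathcal E_j$ be the event $d_j\in B_j$. It has probability at most $1/2$, because $d_j$ is uniformly distributed.

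Suppose the projections are surjective. By Scott's lemma \cite[p.328]{Scott}, $B$ is a direct product of full diagonal subgroups, indexed by a partition of $\{1,\ldots,k\}$ into parts of size at least $2$. Choose a fixed-point-free permutation $j\mapsto j'$ that preserves each part. There are isomorphisms $\psi_j:S_{j'}\to S_j$ such that $d\in B$ implies $d_j=\psi_j(d_{j'})$. Let $\mathcal E_j$ be the event that this equation holds.

If $\{j,j'\}$ is not a cycle of $\pi$, then one of the two variables in $d_j$ does not occur in $d_{j'}$, so $\mathcal E_j$ has probability $1/|S_j|$. Now suppose $\{j,j'\}$ is a cycle. Fix $a_{j'}$ and set $u=a_j$. The equation takes the form $gu^{-1}=\gamma(u)h$, where $g,h\in S_j$ and $\gamma\in{\rm Aut}(S_j)$ are fixed. If $u_0$ and $vu_0$ are both solutions, then $\gamma(v)^w=v^{-1}$, where $w=gu_0^{-1}$. An automorphism of a nonabelian finite group inverts at most $3/4$ of its elements, so $\mathcal E_j$ has probability at most $3/4$.

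Each event involves at most four of the variables $a_i$, and each variable occurs in at most four events. We can therefore select at least $|J|/13$ events that involve pairwise disjoint sets of variables. These events are independent, so \eqref{e:prob} gives $\fpr(x,\Omega)\leqslant(3/4)^{|J|/13}$, which is small.

\subsection{Character ratios}

Now we prove (ii). By Clifford's theorem, no irreducible constituent of $\chi_Y$ is trivial. So by restricting, we may assume $X=Y\langle x\rangle$. We may also assume $\chi$ is faithful.

Suppose $\chi$ is induced from a proper subgroup $H$. Then $|\chi(x)|/\chi(1)\leqslant\fpr(x,X/H)$. If $Y\leqslant H$, then $H$ is normal and does not contain $x$, so this ratio is zero. Otherwise it is small by (i). So we may assume $\chi$ is primitive.

We will use the standard inequality
\begin{equation}\label{e:avg}
\left|\frac{\chi(x)}{\chi(1)}\right|^2\leqslant\frac1{|D|}\sum_{a\in D}\frac{\chi([x,a])}{\chi(1)},
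\end{equation}
which holds for every subgroup $D$ of $X$. To see this, view $X$ as a group of unitary matrices and use the inner product $\langle u,v\rangle={\rm tr}(v^*u)/\chi(1)$. The average $P$ of the matrices $x^a$, for $a\in D$, is the orthogonal projection of $x$ onto the centralizer algebra of $D$. Thus $|\langle x,1\rangle|^2=|\langle P,1\rangle|^2\leqslant\langle P,P\rangle=\langle P,x\rangle$, which is \eqref{e:avg}.

We now take the cases of Proposition \ref{p:prim} in turn. In case (a), each $a\in A\setminus Z(A)$ is conjugate to $az$ for some scalar $z\ne1$, so $\chi(a)=0$. With $D=A$, the right hand side of \eqref{e:avg} is therefore at most $|C_W(x)|/|W|=1/|[W,x]|$. This is small by Proposition \ref{p:trans}(i).

In case (b), $\chi_A$ is a multiple of $\theta_1\otimes\cdots\otimes\theta_k$, where $\theta_i\in\Irr(S_i)$ has degree at least $2$. The permutation $\pi$ induced by $x$ moves at least $\sigma/c_1$ indices, so there is a set $I$ of at least $\sigma/(3c_1)$ indices with $I\cap I\pi=\emptyset$. Let $D=\prod_{i\in I}S_i$ and write $a=\prod_{i\in I}a_i$. Then $[x,a]$ is the product of the elements $(a_i^{-1})^x$ and $a_i$, which lie in distinct components. Hence
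\[
\frac{\chi([x,a])}{\chi(1)}=\prod_{i\in I}\frac{|\theta_i(a_i)|^2}{\theta_i(1)^2}.
\]
The average of this over $D$ is $\prod_{i\in I}\theta_i(1)^{-2}\leqslant4^{-|I|}$, which is small.

In case (c), we have $[Y,M]\leqslant R=Z(Y)$, so $[Y,M]=1$ by the three subgroups lemma. Write $x=yz$ with $y\in Y$ and $z\in M$. Then $z$ is central in $X=Y\langle z\rangle$, so it is a scalar. Thus $\chi_Y$ is irreducible and $|\chi(x)|=|\chi(y)|$, and we apply \eqref{e:qs}.

\medskip
Theorem \ref{t:fin} is now proved.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{The groups satisfying (iii)}

Assume (iii). After discarding the factors of small order, we have a Kegel cover by factors of Lie type. Let $F$ be any finite subgroup of $G$. By Proposition \ref{p:large}(i), there is a Kegel factor $(X,M)$ for $F$, of Lie type, such that $C2^{-c\sigma_T(f)}\leqslant1/|F|$ for all $1\ne f\in F$. Theorem \ref{t:fin} and Proposition \ref{p:reg} now give the following:
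\begin{itemize}
\item[(A)] $F$ has a regular orbit on every transitive $X$-set on which $Y$ acts nontrivially.
\item[(B)] If $\chi\in\Irr(X)$ and $Y\not\leqslant\ker\chi$, then every irreducible character of $F$ is a constituent of $\chi_F$.
\end{itemize}

Let $H$ be a proper subgroup of $G$. Then $G$ acts faithfully on the cosets of $H$, so $Y$ acts nontrivially on some $X$-orbit. By (A), $F$ has a regular orbit. Since $F$ is arbitrary, $H$ is not confined, and (ii) holds.

Now let $I$ be a nonzero ideal of $KG$ and choose $F$ with $I\cap KF\ne0$. Let $\bar K$ be the algebraic closure of $K$ and set $V=\bar K\otimes_K KX/(I\cap KX)$. This is a completely reducible $\bar KX$-module, and it is annihilated by $I\cap KF$. By (B), every irreducible $\bar KX$-module on which $Y$ acts nontrivially is faithful for the algebra $\bar KF$. So $Y$ acts trivially on $V$, which means that $y-1\in I$ for all $y\in Y$. The normal subgroup $\{g\in G: g-1\in I\}$ is therefore nontrivial, and so it is $G$. Thus $I$ contains $\mathfrak a$, which has codimension one, and (i) holds.

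\subsection{The remaining groups}

We begin with a fact about symmetric groups.

\begin{prop}\label{p:alt}
For each $\epsilon>0$, there exists $\delta>0$ such that the following holds for all sufficiently large $n$. Let $H\leqslant S_n$, and suppose $H$ contains a proportion at least $\epsilon$ of some nontrivial conjugacy class of $S_n$. Then $\Alt(\Delta)\leqslant H$ for some set $\Delta$ with $|\Delta|\geqslant\delta n$.
\end{prop}

\begin{proof}
Let $f_1,\ldots,f_m$ be elements of the given class, where $m=\lceil2/\epsilon\rceil$. For a random $g\in S_n$, the probabilities of the events $f_i^g\in H$ sum to at least $2$. By the Bonferroni inequality, some two of these events occur together with probability at least $m^{-2}$. So for some $i\ne j$, the subgroup $H$ contains a proportion at least $m^{-2}$ of the class of $f_i^{-1}f_j$.

Fix $f$ in the class and a point $a$ moved by $f$. Take $f_i=f^{(a\,b_i)}$, where the $b_i$ are distinct points outside $\{a,a^f\}$. Then $f_i$ maps $b_i$ to $a^f$, so the $f_i$ are distinct. Moreover, $f_j$ is the conjugate of $f_i$ by a $3$-cycle. Hence $y=f_i^{-1}f_j$ is nontrivial and moves at most $6$ points.

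Now repeat the argument with $y$ and $m^{-2}$ in place of $f$ and $\epsilon$, choosing the $b_i$ outside the support of $y$. This time $y_j=y_i^{(b_i\,b_j)}$, and $y_i^{-1}y_j=(a^y\,b_j)(b_i\,b_j)$ is a $3$-cycle. So $H$ contains a proportion at least $\delta^2$ of all the $3$-cycles, where $\delta>0$ depends only on $\epsilon$.

The $3$-cycles in $H$ generate a direct product of alternating groups on disjoint sets. If $\Delta$ is the largest of these sets, then the proportion of $3$-cycles lying in $H$ is at most $(|\Delta|/n)^2$. The result follows.
\end{proof}

\begin{prop}\label{p:bad}
Suppose $G$ does not satisfy {\rm (iii)}. Then there exist a set $\Omega$ on which $G$ acts nontrivially, a finite subgroup $E$ and a character $\chi\in\Irr(E)$, such that $\chi$ is not a constituent of the permutation character of any $E$-orbit on $\Omega$.
\end{prop}

\begin{proof}
There are two cases.

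\medskip
\noindent\emph{Case 1. $G$ is finitary over a finite field.}
\medskip

Let $\Omega=W$ be the corresponding module. Fix $1\ne f\in G$ and set $s=|[W,f]|$. Take a Kegel factor $(X,M)$ for $\langle f\rangle$ with $|T|$ large. By Theorem \ref{t:facts}(i), there is a subgroup $E$ of $X$ that maps onto $T$ and is generated by $\alpha\leqslant c_1\log|T|/\log|f^T|$ conjugates of $f$. Each $E$-orbit lies in a coset of $[W,E]$, so its length is at most
\[
s^\alpha\leqslant|T|^{c_1\log s/\log|f^T|}.
\]
Since $|T|\leqslant|f^T|!$, this is less than $|T|^{1/3}$ when $|T|$ is large enough. By Theorem \ref{t:facts}(ii), we can take $\chi$ to be inflated from $T$, with degree greater than every orbit length.

\medskip
\noindent\emph{Case 2. Every Kegel factor for some finite subgroup $F_0$ is alternating.}
\medskip

We first use an argument from the theory of $1$-type groups (see \cite{Mei,DeM}). Embed $F_0$ in a finite simple group $L$ that is not alternating, such as ${\rm SL}_d(2)$ with $d$ large. Choose a finite subgroup $F\geqslant F_0$ of $G$ with $|F|\geqslant|L|$. Let $(X,M)$ be a Kegel factor for $F$, so $X/M=\Alt(\Omega_X)$ for some set $\Omega_X$. We claim that $F$ has no regular orbit on $\Omega_X$.

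Suppose otherwise. Then $F_0$ has at least $|L:F_0|$ regular orbits. So we can identify a subset of $\Omega_X$ with $L$, in such a way that $F_0$ acts on it by right multiplication. Let $X_1$ consist of the elements of $X$ that preserve this subset and act on it as right multiplication by an element of $L$. The resulting homomorphism $X_1\to L$ is injective on $F_0$. It is also surjective, because $L$ acts on itself by even permutations. This gives a Kegel factor for $F_0$ that is not alternating, which is a contradiction.

The Kegel factors for $F$ form a Kegel cover. Let $\Omega$ be the ultraproduct of the sets $\Omega_X$, as in Section \ref{ss:kegel}. Then $G$ acts faithfully on $\Omega$. Since $F$ is finite, the claim implies that $F$ has no regular orbit on $\Omega$.

Now take a Kegel factor $(E,M)$ for $F$, where $E/M=A_n$ and $n$ is large. Let $\lambda$ be a partition of $n$ with at most $\lceil\sqrt n\rceil$ rows and at most $\lceil\sqrt n\rceil$ columns. Let $\chi$ be an irreducible constituent of the restriction of $\chi^\lambda$ to $A_n$, inflated to $E$.

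Let $\omega\in\Omega$ and let $H$ be the image of $E_\omega$ in $A_n$. Every $A_n$-conjugate of $H$ meets the image of $F$ nontrivially. So there exists $1\ne f\in F$ such that $H$ contains a proportion at least $1/|F|$ of $f^{A_n}$, and hence at least $1/(2|F|)$ of $f^{S_n}$. For $n$ large in terms of $|F|$, Proposition \ref{p:alt} gives $\Alt(\Delta)\leqslant H$ with $|\Delta|>\lceil\sqrt n\rceil$. By the branching rule, the restriction of $\chi^\lambda$ to ${\rm Sym}(\Delta)$ contains neither the trivial character nor the sign character. So $E_\omega$ has no nonzero fixed vector in a module affording $\chi$, and Frobenius reciprocity gives the result.
\end{proof}

Suppose $G$ does not satisfy (iii), and take $\Omega$, $E$ and $\chi$ as in Proposition \ref{p:bad}. Then $E$ has no regular orbit on $\Omega$. So the stabilizer of any point moved by $G$ is a proper confined subgroup, and (ii) fails.

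Moreover, the algebra $\mathbb CE$ is not faithful on the permutation module $\mathbb C\Omega$. Its annihilator is defined by linear equations with integer coefficients, so it contains a nonzero element of $\mathbb ZE$ whose coefficients have greatest common divisor $1$. For any field $K$, the image of this element in $KE$ is nonzero and annihilates $K\Omega$. The annihilator of $K\Omega$ in $KG$ is therefore a nonzero ideal. It does not contain $\mathfrak a$, because $G$ acts nontrivially on $\Omega$. So (i) fails over every field.

\medskip
This establishes Theorem \ref{t:main}, together with the assertion in Remark \ref{r:main}(b).

\section{Positive characteristic: Proof of Theorem \ref{t:mod}}\label{s:mod}

Let $G$, $K$ and $\ell$ be as in the theorem. We will use Warning's theorem \cite{War} in the following form: for any system of $s$ homogeneous quadratic equations on a finite-dimensional $\F_q$-space, the proportion of vectors that are solutions is at least $q^{-2s}$.

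\subsection{Choosing the Kegel factors}

Our first step allows us to avoid case (c) of Proposition \ref{p:prim}.

\begin{prop}\label{p:par}
Every finite subgroup $F$ of $G$ has a Kegel factor of Lie type for which $[Y,R]$ is not an $\ell$-group.
\end{prop}

\begin{proof}
We may assume $|F|>60$. Since $G$ is simple, there is a finite subgroup $E\geqslant F$ such that $F\leqslant[E,E]$ and $F\leqslant\langle g^E\rangle$ for all $1\ne g\in F$. Fix $1\ne f\in F$. By Proposition \ref{p:large}(ii), there is a Kegel factor $(X_0,M_0)$ for $E$ such that $T_0=X_0/M_0$ is classical over $\F_q$, in characteristic $p\ne\ell$, and $\nu(f)$ is as large as we wish. Let $V$ be the natural module, and choose an isometry $\hat g$ of $V$ lifting each $g\in E$. In the linear case, we take the zero form on $V$.

For $e\in V$, the span $U$ of the vectors $e\hat g$ is $E$-invariant. It is totally singular if $e$ is singular and $(e,e\hat g)=0$ for all $g\in E$. These conditions amount to at most $2|E|+1$ homogeneous quadratic equations over $\F_q$, so they hold for a proportion at least $q^{-4|E|-2}$ of the vectors. On the other hand, the eigenvectors of $\hat f$ form a proportion at most $|E|q^{-\nu(f)}$. So when $\nu(f)$ is large, we can choose $e$ so that $U$ is totally singular and $\hat f$ is not scalar on $U$. Also $\dim U\leqslant|E|<\dim V$.

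The stabilizer $P$ of $U$ in $T_0$ is a proper parabolic subgroup, and it induces a group between ${\rm PSL}(U)$ and ${\rm PGL}(U)$. By the choice of $E$, the group $F$ maps injectively into ${\rm PSL}(U)$, which is therefore simple. Let $X$ be the preimage of ${\rm PSL}(U)$ in $X_0$, and let $M$ be the kernel of $X\to{\rm PSL}(U)$. Then $(X,M)$ is a Kegel factor for $F$.

Let $Q=O_p(P)$, which lies in $M/M_0$, and let $\bar Y$ and $\bar R$ be the images of $Y$ and $R$ in $P$. Then $[Q,\bar Y]\leqslant Q\cap\bar Y\leqslant\bar R$. Since $C_P(Q)\leqslant Q$ and $\bar Y$ is a nontrivial perfect group, the three subgroups lemma gives $[Q,\bar Y,\bar Y]\ne1$. This is a $p$-subgroup of $[\bar R,\bar Y]$, so $p$ divides $|[Y,R]|$.
\end{proof}

\begin{prop}\label{p:dim}
Let $F$ be a finite subgroup of $G$ and let $N$ be a positive integer. Then $F$ has a Kegel factor $(X,M)$ such that $[Y,R]$ is not an $\ell$-group, and the following hold whenever $Y\leqslant H\leqslant X$ and $1\ne f\in F\cap H$:
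\begin{itemize}
\item[{\rm (i)}] $\fpr(f,\Omega)\leqslant1/|F|$ for every transitive $H$-set $\Omega$ on which $Y$ acts nontrivially.
\item[{\rm (ii)}] $\dim[W,f]\geqslant N$ for every prime $r$ and every finite $\F_rH$-module $W$ on which $Y$ acts nontrivially. In particular, $f$ moves at least $N$ points of any finite $H$-set on which $Y$ acts nontrivially.
\end{itemize}
\end{prop}

\begin{proof}
The factors in Proposition \ref{p:par} form a Kegel cover, to which we apply Proposition \ref{p:large}. By Theorem \ref{t:fin}, part (i) holds for almost all of these factors.

For (ii), we may assume $f$ has prime order and $T$ is classical of large dimension $n$. By parts (i) and (iii) of Theorem \ref{t:facts}, the number $\alpha$ in Proposition \ref{p:trans} is at most $c_7n/\nu(f)$. The Weyl group of $T$ has a section $A_d$ with $d\geqslant n/2-2$. If $A_d$ is a section of ${\rm GL}_m(r)$, then $m\geqslant c_8d$ (see \cite[Theorem 5.7A]{DM}). So Proposition \ref{p:trans}(i) gives $\dim[W,f]\geqslant c_9\nu(f)$, and $\nu(f)\to\infty$.
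\end{proof}

\subsection{Free submodules}

Suppose $I$ is a nonzero ideal of $KG$ that does not contain $\mathfrak a$. Choose a finite subgroup $F$ with $I\cap KF\ne0$ and set $t=|F|$. Take $(X,M)$ as in Proposition \ref{p:dim}, with $N=2t^3+2t+1$.

Since $G$ is simple, no element $1\ne g\in G$ satisfies $g-1\in I$. So $X$ acts faithfully on $\bar K\otimes_K KX/(I\cap KX)$. As $[Y,R]$ is not an $\ell$-group, it acts nontrivially on some composition factor $V$ of the restriction of this module to $YF$. We will find a vector $v\in V$ whose images under $F$ are linearly independent. This is a contradiction, because $I\cap KF$ annihilates $V$.

The module $V$ is induced from a primitive irreducible module $V_1$ for some subgroup $H$ of $YF$. If $Y\not\leqslant H$, then $F$ has a regular orbit on the cosets of $H$, by Propositions \ref{p:dim}(i) and \ref{p:reg}(i). In this case, we take any nonzero vector $v$ in a summand belonging to that orbit.

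So we may assume $H=YF_1$, where $F_1=F\cap H$. Then $F$ permutes the summands of $V$ transitively, with stabilizer $F_1$. It therefore suffices to find $v\in V_1$ whose images under $F_1$ are linearly independent. The normal subgroup $[Y,R]$ acts nontrivially on $V_1$, so the image of $Y$ in ${\rm GL}(V_1)$ is neither trivial nor quasisimple. Thus the image of $H$ satisfies (a) or (b) in Proposition \ref{p:prim}.

\medskip
\noindent\emph{Case (a).}
\medskip

Consider the tuples $(e_1,\ldots,e_t)\in W^t$ such that $(e_i,e_j^f)=0$ for all $i,j$ and all $f\in F_1$. By Warning's theorem, they form a proportion at least $r^{-2t^3}$ of $W^t$. For a fixed $1\ne f\in F_1$, Proposition \ref{p:dim}(ii) shows that the vectors $[e_1,f],\ldots,[e_t,f]$ are linearly dependent for a proportion at most $r^{t-N}$ of all tuples. Since $t\,r^{t-N}<r^{-2t^3}$, there is a totally isotropic $F_1$-submodule $U$ of $W$ with $\dim[U,f]\geqslant t$ for all $1\ne f\in F_1$.

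The preimage $D$ of $U$ in $A$ is abelian and $F_1$-invariant. The form is nondegenerate, so $A$ permutes transitively the $|U|$ linear characters of $D$ that extend the scalar character of $Z(A)$. Hence they all occur as weights of $D$ on $V_1$. An element $1\ne f\in F_1$ fixes a proportion at most $1/|[U,f]|\leqslant r^{-t}<1/t$ of these weights. By Proposition \ref{p:reg}(i), some weight has trivial stabilizer in $F_1$. We take $v$ to be a corresponding weight vector.

\medskip
\noindent\emph{Case (b).}
\medskip

Here $V_1=U_0\otimes U_1\otimes\cdots\otimes U_k$, where $U_0$ is a multiplicity space and $U_i$ is an irreducible $S_i$-module of dimension at least $2$ for $i\geqslant1$. By the Skolem--Noether theorem, each $f\in F_1$ acts as a tensor product of linear isomorphisms $\phi_{f,i}:U_i\to U_{i\pi_f}$. Here $\pi_f$ is the permutation of the components induced by $f$, extended to fix $0$.

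The field $\bar K$ is infinite. So we can choose nonzero vectors $u_i\in U_i$ such that $\phi_{f,i}(u_i)$ is not proportional to $u_{i\pi_f}$, for all $f\in F_1$ and all $i$ moved by $\pi_f$. Set $v=u_0\otimes\cdots\otimes u_k$.

By Proposition \ref{p:dim}(ii), each $1\ne f\in F_1$ moves at least $t$ indices. We can therefore assign to each such $f$ an index $j(f)$ moved by $\pi_f$, with all of these indices distinct. Choose linear functionals $\mu_i$ on $U_i$ such that $\mu_i(u_i)\ne0$ for all $i$, and $\mu_{j(f)}$ vanishes on the $j(f)$-th factor of $vf$. Then $\mu=\mu_0\otimes\cdots\otimes\mu_k$ satisfies $\mu(v)\ne0$ and $\mu(vf)=0$ for all $1\ne f\in F_1$. The translates of $\mu$ under $F_1$ now show that the vectors $vf$ are linearly independent.

\medskip
We have reached a contradiction in each case, and Theorem \ref{t:mod} follows.

\end{document}
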